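# Infinitely many positive solutions of critical elliptic equations without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N\ge p^2$. We prove that the coercive critical equation $-\Delta_pu+hu^{p-1}=u^{p^*-1}$ has infinitely many positive solutions, under a condition on $h$ at a single point and with no symmetry or smallness assumption. On $\mathbb R^N$ it suffices that $h$ is positive somewhere and is $O(|x|^{-s})$ for some $s>p$. On a closed manifold with $p=2$ it suffices that $h>\frac{N-2}{4(N-1)}\mathrm{Scal}$ somewhere, which gives a converse to Druet's compactness theorem. For the Neumann problem no further condition is needed. In particular, the Lin–Ni conjecture fails in every smooth bounded domain of dimension $N\ge4$.

## 1. Introduction

The usual approach to perturbed critical equations, due to Aubin and Brezis–Nirenberg, works below the energy of one bubble, where compactness holds. Baldelli and Guarnotta [BG] use it to find one solution of a critical $p$-Laplace equation on $\mathbb R^N$ with a small singular and convective perturbation. We study what happens above this threshold for the basic lower-order perturbation, a potential of arbitrary size.

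Throughout, $p>1$, $N\ge p^2$ and $q=p^*=Np/(N-p)$. The best constant in $\|\nabla u\|_p^p\ge S\|u\|_q^p$ on $\mathbb R^N$ is $S$. We consider

$$-\Delta_pu+h(x)u^{p-1}=u^{q-1},\qquad u>0,\quad u\in X,\tag{1}$$

with $h$ continuous, in three settings.

- **(E)** $M=\mathbb R^N$, $X=D^{1,p}(\mathbb R^N)$, and $|h(x)|\le C(1+|x|)^{-s}$ for some $s>p$.
- **(C)** $M$ is a closed connected Riemannian $N$-manifold and $X=W^{1,p}(M)$.
- **(N)** $M=\overline\Omega$ for a smooth bounded domain $\Omega\subset\mathbb R^N$, $X=W^{1,p}(\Omega)$, and the boundary condition is $\partial_\nu u=0$.

We always assume **coercivity**:

$$Q(u):=\int_M\big(|\nabla u|^p+h|u|^p\big)\ge c\|u\|_X^p.$$

This holds, for example, if $h\ge0$ and $h\not\equiv0$. The *energy* of a solution is $E(u)=S^{-N/p}\int u^q$, so the standard bubble has energy $1$. Put $c_N=\frac{N-2}{4(N-1)}$.

### Results

**Theorem A.** *In setting (E), if $h$ is positive at some point, then (1) has infinitely many solutions.*

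**Theorem B.** *In setting (C), equation (1) has infinitely many solutions in each of the following cases:*

1. *$p=2$ and $h>c_N\mathrm{Scal}$ at some point;*
2. *$p<2$;*
3. *$p>2$ and $\mathrm{Scal}<0<h$ at some point.*

*In case 1, if $h$ is smooth, the solution set is unbounded in $L^\infty$. If moreover $h>c_N\mathrm{Scal}$ everywhere and $N\ne6$, the energies are unbounded.*

**Theorem C.** *In setting (N), equation (1) always has infinitely many solutions. In particular, for every smooth bounded domain $\Omega\subset\mathbb R^N$ with $N\ge4$ and every $\mu>0$, the problem*

$$-\Delta u+\mu u=u^{\frac{N+2}{N-2}}\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega\tag{2}$$

*has infinitely many positive solutions, and they form an unbounded set in $L^\infty$.*

In all three theorems the solutions have pairwise different energies, so they are not copies of one another under symmetries.

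### Previously known results

**Whole space.** For $p=2$ and $h\ge0$, Benci and Cerami [BeC] found one solution under the smallness condition $\|h\|_{N/2}<(2^{2/N}-1)S$. Alves [Al] extended this to the $p$-Laplacian.

Infinitely many solutions were obtained for $p=2$ and suitable radial $h$ by Chen–Wei–Yan [CWY] ($N\ge5$) and Vétois–Wang [VW] ($N=4$). Peng–Wang–Yan [PWY] reduced the symmetry to rotations of a plane. These constructions also allow nondecaying $h$ and describe the shape of the solutions. Without symmetry, such multiplicity was known for subcritical equations [CPS, MP].

**Closed manifolds, $p=2$.** For $N\ge4$, Aubin [Au] found a minimizer when $h<c_N\mathrm{Scal}$ somewhere. Bahri and Brezis [BB] asked whether coercivity alone gives one solution, and treated $N\le5$. The recent preprint [Y] answers this existence question in all dimensions. We do not use it.

If $h<c_N\mathrm{Scal}$ everywhere, the solution set is compact (Li–Zhu [LZ] for $N=3$, Druet [D3] in general). Theorem B shows that for $N\ge4$ compactness fails as soon as the opposite strict inequality holds at one point. Earlier blow-up examples use symmetric or specially constructed data, or let the equation vary; see [RV].

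**Neumann problem.** Lin and Ni [LN] conjectured that (2) has only the constant solution for small $\mu$. This is true for convex domains when $N=3$ [Z]. It is also true under an energy bound for domains of positive mean curvature when $N=3$ or $N\ge7$ [DRW]. It was known to fail in all domains for $N=4,5,6$ [RW, WXY]. Wang–Wei–Yan [WWY] found infinitely many solutions for fixed $\mu$ in certain symmetric domains.

To my knowledge, Theorems A–C are new even for $p=2$.

### Sharpness and scope

For $p=2$ the condition $N\ge p^2$ cannot be dropped in Theorem C, by [Z]. The condition $s>p$ is also sharp: for $h=(1+|x|^2)^{-p/2}$, the Pohozaev identity $\int(ph+x\cdot\nabla h)u^p=0$ excludes solutions.

We prove that the energies are unbounded only in the case stated in Theorem B. We do not treat the singular and convective terms of [BG].

### Method

For each large $k=2^\ell$ we find a Palais–Smale level strictly above $k$ and within $o(1)$ of $k$. Bubbles carry integer energy, or half-integer energy at a boundary. The small excess over $k$ must therefore belong to a true solution.

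For the upper bound, we sweep out $M$ by one-dimensional fibres and put $k$ bubbles on a common fibre. Two of them are then within distance $O(1/k)$, and they can be merged at total cost $o(1)$. The strict lower bound is an improved Sobolev inequality for functions with $k$ balanced peaks. A parity argument links the two.

Several ideas come from elsewhere. Weighted configurations of bubbles are due to Bahri and Coron [BaC], and improved inequalities under balancing conditions go back to Aubin. The parity count on a binary tree is the one behind Gromov's waist theorem [Gr]; see also [Gu, KHA].

## 2. The general theorem

Let $\Sigma=M$ in settings (C) and (N), and let $\Sigma=\mathbb R^N\cup\{\infty\}$ in setting (E). For $u\in X$ with $u_+\ne0$ put

$$E(u)=\left(\frac{Q(u)}{S\|u_+\|_q^p}\right)^{N/p},\qquad \mathcal M=\{u\in X:\|u_+\|_q=1\}.$$

The functional $E$ is $C^1$, homogeneous of degree zero, and bounded below by a positive constant. On solutions it agrees with the energy defined above. For $u\in\mathcal M$, let $\nu_u$ be the probability measure $u_+^q\,d\mathrm{vol}$ on $\Sigma$. We often use $p/N+p/q=1$.

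Our local hypothesis is the following.

**(H)** *There are a nonempty open set $D$ in the interior of $M$ and $\delta>0$ such that*
$$Q(v)\ge S\|v\|_q^p+\delta\|v\|_p^p\qquad\text{for all }v\in C_c^\infty(D).$$

**Theorem 1.** *Assume (H). There are numbers $\eta_k\to0$ with the following property. For every sufficiently large power of two $k$, there are a solution $u_k$ of (1) and $j_k\in\frac12\mathbb Z_{\ge0}$ such that*
$$k<E(u_k)+j_k\le k+\eta_k.$$

### Standard facts

Let $U(y)=c(1+|y|^{p/(p-1)})^{-(N-p)/p}$ with $\|U\|_q=1$. Then $\|\nabla U\|_p^p=S$ and $-\Delta_pU=SU^{q-1}$. Write $U_{x,\rho}=\rho^{-(N-p)/p}U((\cdot-x)/\rho)$. A *rescaling* of $v$ is a function $\rho^{(N-p)/p}v(x+\rho\,\cdot)$. In the following facts we pass to subsequences when necessary.

**(F1) Concentration-compactness** [Li, BTW]. If $u_n\rightharpoonup u$ in $X$, then, as measures on $\Sigma$,
$$|u_n|^q\to|u|^q+\sum_j\alpha_j\delta_{x_j},\qquad \lim|\nabla u_n|^p\ge\sum_jS_j\alpha_j^{p/q}\delta_{x_j}.$$
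Here $S_j=S$ if $x_j\notin\partial\Sigma$. Otherwise $S_j=c_*S$, with $c_*>0$ depending only on $\Omega$ and $p$. Moreover, a nonnegative normalized minimizing sequence for $S$ on $\mathbb R^N$ has rescalings that converge to $U$ in $L^q$.

**(F2) Profile decomposition** [So]. A bounded sequence $v_n$ in $D^{1,p}(\mathbb R^N)$ has at most countably many profiles $w^j\ne0$, each a weak limit of rescalings of $v_n$, such that $\lim\|v_n\|_q^q=\sum_j\|w^j\|_q^q$.

**(F3) Classification** [CGS, DMMS, Ve, Sc]. Every nonzero nonnegative solution $w\in D^{1,p}(\mathbb R^N)$ of $-\Delta_pw=w^{q-1}$ is a multiple of some $U_{x,\rho}$. In particular $\int w^q=S^{N/p}$.

**(F4) Convergence of gradients** [BM]. Suppose $v_n\rightharpoonup v$ in $W^{1,p}_{\rm loc}$ and $-\Delta_pv_n=f_n+g_n$, with $f_n$ bounded in $L^1_{\rm loc}$ and $g_n\to0$ in $W^{-1,p'}_{\rm loc}$. Then $\nabla v_n\to\nabla v$ almost everywhere.

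**(F5) Local isoperimetry** [D1]. If $\mathrm{Scal}(x_0)<N(N-1)K$, then domains in a small ball about $x_0$ have at least the perimeter of a ball of equal volume in the space form of curvature $K$.

By standard regularity theory and the strong maximum principle, nonzero nonnegative weak solutions of (1) are $C^1$ and positive.

**Lemma 2.** *Hypothesis (H) holds if one of the following is true at an interior point $x_0$:*

- *(a) $h(x_0)>0$, and either $M$ is flat near $x_0$ or $\mathrm{Scal}(x_0)<0$;*
- *(b) $p=2$ and $h(x_0)>c_N\mathrm{Scal}(x_0)$;*
- *(c) $p<2$ and $h(x_0)>0$.*

*Proof.* The flat case is the Sobolev inequality. Otherwise take $K$ as in (F5) and let $D$ be a small ball about $x_0$. Symmetrization replaces $|v|$ by a radial nonincreasing function $f$ on the space form, with the same Lebesgue norms and no larger gradient norm.

For (a), take $K=0$. For (b), take $\mathrm{Scal}(x_0)<N(N-1)K<h(x_0)/c_N$. Conformal covariance gives
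$$\int\big(|\nabla f|^2+c_NN(N-1)Kf^2\big)\ge S\|f\|_q^2,$$
and (H) follows.

For (c), write the model metric as $\phi^2|dx|^2$ with $\phi=(1+K|x|^2/4)^{-1}$, and let $f$ be supported in $\{|x|\le\rho\}$. The Euclidean Sobolev inequality for $\phi^{(N-p)/p}f$ gives, with norms taken in the model,
$$S\|f\|_q^p\le\|\nabla f\|_p^p+C\int\big(|x||\nabla f|^{p-1}f+|x|^pf^p\big)\,dx.$$
Since $f$ is radial and nonincreasing, $\int|x||\nabla f|f^{p-1}dx=\frac Np\int f^pdx$. By Hölder's inequality,
$$\int|x||\nabla f|^{p-1}f\le\Big(\int|x||\nabla f|f^{p-1}\Big)^{p-1}\Big(\int|x|f^p\Big)^{2-p}\le C\rho^{2-p}\int f^p.$$
For small $D$ the error is absorbed by the potential term. ∎

A *Palais–Smale sequence at level $c$* is a sequence $u_n\in\mathcal M$ with $E(u_n)\to c$ and $E'(u_n)\to0$ in $X^*$. The next lemma is a form of Struwe's global compactness theorem [St].

**Lemma 3.** *If there is a Palais–Smale sequence at a level $c\notin\frac12\mathbb Z$, then (1) has a solution $u$ with $c-E(u)\in\frac12\mathbb Z_{\ge0}$.*

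*Proof.* The functions $v_n=Q(u_n)^{1/(q-p)}u_n$ are bounded in $X$ and satisfy
$$\tfrac1pQ'(v_n)-(v_n)_+^{q-1}\to0\ \text{ in }X^*,\qquad \int(v_n)_+^q\to cS^{N/p}.$$
Testing with $(v_n)_-$ and using coercivity gives $(v_n)_-\to0$ in $X$. So we may assume $v_n\ge0$ and $v_n\rightharpoonup u$. By (F4), $u$ is a nonnegative weak solution. By the Brezis–Lieb lemma, it suffices to show that
$$\lim\|v_n-u\|_q^q\in\tfrac12S^{N/p}\,\mathbb Z.$$
The assumption on $c$ then forces $u\neq0$.

In setting (E), apply (F2) to $v_n-u$. Since $v_n-u\rightharpoonup0$, the parameters of each profile leave every compact subset of $\mathbb R^N\times(0,\infty)$. The corresponding rescalings of $u$ tend weakly to zero, so the profile is a weak limit of rescalings of $v_n$. The potential term disappears in the limit because $h\in L^{N/p}$. By (F4) and (F3), each profile has mass $S^{N/p}$.

In settings (C) and (N), consider the atoms $\alpha_j\delta_{x_j}$ given by (F1). Testing the equation with $v_n$ times shrinking cutoffs shows that $\lim|\nabla v_n|^p$ has mass $\alpha_j$ at $x_j$. Hence $\alpha_j\ge S_j^{N/p}$, and there are finitely many atoms.

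Cut off $v_n-u$ near one atom, and use a chart whose differential at $x_j$ is an isometry. If $x_j\in\partial\Omega$, choose the chart to flatten the boundary and extend the function evenly. Now apply (F2). All profiles concentrate at $x_j$, so the rescaled metrics converge to the Euclidean one.

By (F4), each profile is either a nonnegative entire solution of $-\Delta_pw=w^{q-1}$, or the even extension of a nonnegative Neumann solution on a half-space. The latter is again an entire solution. By (F3), $\alpha_j\in S^{N/p}\mathbb Z$ at interior atoms and $2\alpha_j\in S^{N/p}\mathbb Z$ at boundary atoms. ∎

## 3. A test family of energy at most $k+o(1)$

Fix $a$ with $1<a<\min\{p,2\}$. Constants in this section do not depend on $k$.

**Lemma 4.** *The space $\Sigma$ has the structure of a compact smooth Riemannian manifold, with distance $d$, compatible with the smooth structure of $M$. For some $\bar\varepsilon>0$ there is a continuous family of nonnegative functions $\varphi_{x,\varepsilon}\in\mathcal M$, indexed by $(x,\varepsilon)\in\Sigma\times(0,\bar\varepsilon]$, such that:*

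- *(B1) $E(\varphi_{x,\varepsilon})\le1+C_0\varepsilon^a$, and $E(\varphi_{x,\varepsilon})\le3/4$ if $x\in\partial\Sigma$;*
- *(B2) $\nu_{\varphi_{x,\varepsilon}}\to\delta_{x_0}$ as $(x,\varepsilon)\to(x_0,0)$;*
- *(B3) $\|\varphi_{x,\varepsilon}-\varphi_{x',\varepsilon}\|_q\le Cd(x,x')/\varepsilon$.*

*Proof.* Since $N\ge p^2$, we have $a<p\le(N-p)/(p-1)$. The following integral is therefore finite, and scaling gives
$$\int_{\mathbb R^N}|y|^a\big(|\nabla U_{0,\varepsilon}|^p+|y|^{-p}U_{0,\varepsilon}^p+U_{0,\varepsilon}^q\big)\,dy=C\varepsilon^a.\tag{3}$$

*Setting (C).* In normal coordinates at $x$, multiply $U_{0,\varepsilon}$ by a fixed radial cutoff and normalize. The volume element is $1+O(|y|^2)$. So (3) bounds the errors from the metric, the cutoff and the potential, which gives (B1). Property (B2) is clear. Property (B3) follows by differentiating in $x$, since $\|\nabla U_{0,\varepsilon}\|_q=C/\varepsilon$.

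*Setting (N).* Normalize $U_{x,\varepsilon}|_\Omega$. Its $L^q$ norm is bounded below, so (B2) and (B3) hold as before. The potential contributes $O(\varepsilon^a)$ by (3).

Choose $R$ such that $|\nabla U|^p\ge SU^q$ for $|y|\ge R$. If $\operatorname{dist}(x,\partial\Omega)\ge R\varepsilon$, subtracting the integrals over $\mathbb R^N\setminus\Omega$ gives
$$\int_\Omega|\nabla U_{x,\varepsilon}|^p\le S\int_\Omega U_{x,\varepsilon}^q\le S\|U_{x,\varepsilon}\|_{L^q(\Omega)}^p.$$
Otherwise, as $\varepsilon\to0$, the domains $(\Omega-x)/\varepsilon$ subconverge to a half-space $H$ with $0\in\overline H$ and $\operatorname{dist}(0,\partial H)\le R$. Since $\partial_\nu U\le0$ on $\partial H$, integration by parts gives $\int_H|\nabla U|^p\le S\int_HU^q$. The limiting energy is thus at most $\int_HU^q$. This is uniformly less than $1$, and it equals $1/2$ when $0\in\partial H$. This proves (B1).

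*Setting (E).* We may assume $p<s<N$. Regard $z=(x,\rho)$ as a point of the hyperbolic half-space, and put $\langle z\rangle=(1+|z|^2)^{1/2}$. Since $\|\partial_zU_z\|_q\le C/\rho$, the map $z\mapsto U_z\in L^q$ is Lipschitz for the hyperbolic metric.

We have $U_z(y)^p\le C\rho^a(\rho+|y-x|)^{-(N-p+a)}$. Hence
$$\int|h|U_z^p\le C(\rho/\langle z\rangle)^a\langle z\rangle^{p-s}.\tag{4}$$
For $|z|\le1$ this is immediate. For $|z|\ge1$, note that $\int|y|^{-s}(\rho+|y-x|)^{-(N-p+a)}dy$ is homogeneous of degree $p-a-s$ in $z$ and bounded on $|z|=1$.

Choose $\beta\ge1$ with $\beta(s-p)\ge a$, and put $J(z)=\langle z\rangle^{\beta-1}z$. Since $|DJ|\le\beta\langle z\rangle^{\beta-1}$, the map $J$ is hyperbolically Lipschitz. By (4),
$$\int|h|U_{J(z)}^p\le C(\rho/\langle z\rangle^2)^a.$$

Let $\Theta$ be an isometry from the Poincaré ball onto the half-space with $\Theta(0)=(0,1)$. Identify $S^N$ with $\Sigma$ through the boundary values of $J\circ\Theta$, and set
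$$\varphi_{\xi,\varepsilon}=U_{J\Theta((1-\varepsilon)\xi)},\qquad \xi\in S^N.$$
The hyperbolic cosine of the distance from $z$ to $(0,1)$ is $\langle z\rangle^2/(2\rho)$. So $z=\Theta((1-\varepsilon)\xi)$ satisfies $\rho/\langle z\rangle^2\le\varepsilon$, which gives (B1). The hyperbolic distance between $(1-\varepsilon)\xi$ and $(1-\varepsilon)\xi'$ is at most $d(\xi,\xi')/\varepsilon$, which gives (B3). Finally, $U_z^q\,dy\to\delta_{x_0}$ as $z\to(x_0,0)$, and $U_z^q\,dy\to\delta_\infty$ as $|z|\to\infty$. This is (B2). ∎

We combine bubbles by $\ell^p$-sums. The classical convexity of $\int|\nabla u|^p$ in the variable $u^p$ then removes the need for interaction estimates.

**Lemma 5.** *If $u_1,\dots,u_m\in X$ are nonnegative and nonzero, and $u=(\sum u_i^p)^{1/p}$, then $E(u)\le\sum E(u_i)$.*

*Proof.* Hölder's inequality gives $|\nabla u|^p\le\sum|\nabla u_i|^p$, so $Q(u)\le\sum Q(u_i)$. Also $u^q\ge\sum u_i^q$. Therefore
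$$Q(u)\le S\sum E(u_i)^{p/N}\|u_i\|_q^p\le S\Big(\sum E(u_i)\Big)^{p/N}\|u\|_q^p.\qquad∎$$

**Lemma 6.** *There is a continuous map $F:\Sigma\to\mathbb R^{N-1}$ with the following properties.*

1. *Among any $k\ge2$ points in one fibre of $F$, two are at distance at most $C/k$.*
2. *The set $D$ contains a smooth coordinate ball, identified with $B(0,1)\subset\mathbb R^N$, on which $F(x)=(x^1,\dots,x^{N-1})$.*

*Proof.* Take a smooth triangulation of $\Sigma$. Send its vertices to points in general position in $\mathbb R^{N-1}$ and extend affinely. On each $N$-simplex the map has rank $N-1$, so its fibres there are segments or points. Some simplex contains a fixed fraction of the $k$ points, which proves the first property.

For the second, choose suitable affine coordinates in an open $N$-simplex meeting $D$. Then translate and dilate both the coordinates and $F$. ∎

Let $\Delta=\{t\in[0,1]^k:\sum t_i=1\}$, and put
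$$\varepsilon_1=k^{-(a+1)/(2a)},\qquad \eta_k=C_0k\varepsilon_1^a=C_0k^{-(a-1)/2}.$$
Then $\eta_k\to0$ and $k\varepsilon_1\to\infty$. For $(x,t,\varepsilon)\in\Sigma^k\times\Delta\times(0,\varepsilon_1]$ define
$$\gamma(x,t,\varepsilon)=\frac{g}{\|g\|_q},\qquad g=\Big(\sum_it_i^{p/q}\varphi_{x_i,\varepsilon}^p\Big)^{1/p}.$$
This map is invariant under permutations of the pairs $(x_i,t_i)$. It is continuous into $\mathcal M$, because the $\ell^p$ norm is Lipschitz and is $C^1$ away from the origin.

We have $\|g\|_q\ge1$ and $t_i^{1/q}\varphi_{x_i,\varepsilon}\le g\le\sum_jt_j^{1/q}\varphi_{x_j,\varepsilon}$. Together with (B2), this gives:

**(B4)** If the parameters tend to $(x,t,0)$, every limit of $\nu_\gamma$ is supported in $\{x_1,\dots,x_k\}$. If these points are distinct, the limit is $\sum t_i\delta_{x_i}$.

**Proposition 7.** *For large $k$,*
$$E(\gamma(x,t,\varepsilon))\le k(1+C_0\varepsilon^a)\le k+\eta_k.$$
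*Moreover, $E(\gamma(x,t,\varepsilon))<k$ in each of the following cases:*

1. *some $t_i=0$, or some $x_i\in\partial\Sigma$;*
2. *$x_i=x_j$ for some $i\ne j$;*
3. *$\varepsilon=\varepsilon_1$ and $F(x_1)=\dots=F(x_k)$.*

*Proof.* The first bound and case 1 follow from (B1) and Lemma 5. In cases 2 and 3 we may assume that all $t_i>0$. By Lemma 6 and (B3), two of the bubbles, say $\varphi$ and $\varphi'$, satisfy $\|\varphi-\varphi'\|_q\le C/(k\varepsilon_1)=o(1)$.

Their weighted $\ell^p$-sum is a multiple of $v=(\theta\varphi^p+(1-\theta)\varphi'^p)^{1/p}$ for some $\theta\in[0,1]$. We have $|v-\varphi|\le|\varphi'-\varphi|$ and $Q(v)\le\max\{Q(\varphi),Q(\varphi')\}$. Hence $E(v)\le1+o(1)$. Lemma 5, applied to this pair and the other $k-2$ bubbles, gives $E(\gamma)\le k-1+o(1)$. ∎

## 4. A barrier strictly above level $k$

From now on $k=2^\ell$ is fixed, so large that Proposition 7 holds and $\eta_k<1/2$. Constants may now depend on $k$. Balls and differences of points refer to the chart of Lemma 6.

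### A manifold of configurations

Label $k$ points by the words $i=i_1\dots i_\ell\in\{\pm1\}^\ell$, the leaves of a binary tree. To each of the $k-1$ words $w$ of length less than $\ell$, attach a unit vector $e_w\in S^{N-1}$. Put
$$y_i=\sum_{n=1}^\ell4^{-n}\,i_n\,e_{i_1\dots i_{n-1}}.\tag{5}$$
Then $|y_i|<1/3$. Looking at the first letter where two words differ gives $|y_i-y_j|\ge4^{-\ell}$ for $i\ne j$. Let $Y\subset(\mathbb R^N)^k$ be the set of all these configurations.

Let $W=\{v\in\mathbb R^k:\sum v_i=0\}$. In each coordinate, (5) is the expansion in the Haar basis of $W$. So $(e_w)\mapsto(y_i)$ is the restriction of a linear isomorphism $(\mathbb R^N)^{k-1}\to W^N$, and $Y$ is a closed manifold of dimension $(N-1)(k-1)$.

Let $G\subset S_k$ be the automorphism group of the tree, which has order $2^{k-1}$. Swapping the two subtrees at $w$ replaces $e_w$ by $-e_w$ and permutes the other vectors. Thus $G$ preserves $Y$. It acts freely, since the $y_i$ are distinct.

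The map $Y\to W^{N-1}$, $y\mapsto(F(y_i))_i$, vanishes exactly when every $e_w=(0,\dots,0,\pm1)$. At these two poles $F|_{S^{N-1}}$ is a local diffeomorphism. Hence:

**(Y)** *The map $y\mapsto(F(y_i))_i$ has exactly $2^{k-1}$ zeros on $Y$. They are nondegenerate and form one $G$-orbit.*

### The barrier

Let $r=4^{-\ell}/5$. Fix $\zeta\in C_c(B(0,2r))$ with $0\le\zeta\le1$ and $\zeta=1$ on $B(0,r)$. For a probability measure $\nu$ on $\Sigma$ and $y\in Y$, define
$$m_i=\int\zeta(x-y_i)\,d\nu,\qquad b_i=\int\zeta(x-y_i)(x-y_i)\,d\nu,\qquad \kappa=\int\min\{r,\min_i|x-y_i|\}\,d\nu.$$
The last integrand is taken to be $r$ outside the chart. These quantities are jointly continuous in $(\nu,y)$ for weak convergence of measures.

Call $(\nu,y)$ *balanced* if all $m_i$ are equal and all $b_i=0$. Define
$$L_\sigma=\{u\in\mathcal M:\ (\nu_u,y)\text{ is balanced and }\kappa(\nu_u,y)=\sigma\text{ for some }y\in Y\}.$$

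Write $\nu_i=\nu(B(y_i,r))$ and $\nu_0=1-\sum_i\nu_i$. Since $\nu_i\le m_i\le\nu_i+\nu_0$, a balanced pair satisfies
$$\nu_0\le\kappa/r,\qquad \nu_i\ge1/k-2\nu_0.\tag{6}$$

**Proposition 8.** *For all sufficiently small $\sigma>0$, we have $\inf_{L_\sigma}E>k$.*

The proof uses a truncation inequality. Let $\omega=1$ in settings (C) and (N), and $\omega=(1+|x|)^{-s}$ in setting (E). Put
$$\lambda(u)=\Big(\int\omega|u|^p\Big)^{1/p}.$$
Then $\omega\le1$, $|h|\le C\omega$ and $\omega\in L^{N/p}$. So $\lambda(u)\le C\|u\|_q$, and $\lambda(u_n)\to0$ whenever $u_n\rightharpoonup0$ in $X$.

**Lemma 9.** *Let $B_1,\dots,B_k\Subset D$ be disjoint open balls. Let $\psi$ be smooth with $0\le\psi\le1$ and $1-\psi$ compactly supported in $\bigcup B_i$. Put $\chi=1-\psi^p$. There are $c,C>0$ such that every nonzero $u\ge0$ in $X$ admits a level $0<T\le C\lambda(u)$ with*
$$Q(u)\ge S\sum_i\|\chi(u-T)_+\|_{L^q(B_i)}^p+c\big(\lambda(u)^p+\|\psi u\|_q^p\big).$$

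*Proof.* Write $\lambda=\lambda(u)$, and let $K>1$ be a constant to be chosen. We have
$$\int_0^\infty pT^{p-1}\Big(\int_{\{u>T\}}\omega\Big)dT=\lambda^p.$$
Hence there is $T\in[K\lambda,K^2\lambda]$ such that $A=\{u>T\}$ satisfies
$$T^p\int_A\omega\le\frac{\lambda^p}{\log K},\qquad\int_A\omega\le K^{-p}.$$
The second bound is Chebyshev's inequality.

Put $w=(u-T)_+$ and $z=\min\{u,T\}$. The gradient energy of $u$ splits exactly between $w$ and $z$, and $0\le u^p-w^p-z^p\le pTu^{p-1}\mathbf 1_A$. By Hölder's inequality,
$$Q(u)\ge Q(w)+Q(z)-C(\log K)^{-1/p}\lambda^p.\tag{7}$$

Where $\psi>0$, we have $\nabla(\chi w)=\chi\nabla w+\psi^p(-pw\nabla\psi/\psi)$. Since $\chi+\psi^p=1$, convexity gives
$$|\nabla(\chi w)|^p\le\chi|\nabla w|^p+p^pw^p|\nabla\psi|^p.$$
This also holds where $\psi=0$. Combining it with $2^{1-p}|\nabla(\psi w)|^p\le\psi^p|\nabla w|^p+w^p|\nabla\psi|^p$, we get
$$|\nabla w|^p\ge|\nabla(\chi w)|^p+2^{1-p}|\nabla(\psi w)|^p-(p^p+1)|\nabla\psi|^pw^p.$$

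The function $\nabla\psi$ is continuous, has compact support, and vanishes where $\psi=0$. So for each $\theta>0$ there is $C_\theta$ with $(p^p+1)|\nabla\psi|^p\le(\theta+C_\theta\psi^p)\omega$. Also $|h|(1-\chi^p)\le C\omega\psi^p$. The Sobolev inequality now gives
$$Q(w)\ge Q(\chi w)+2c_1\|\psi w\|_q^p-\theta\lambda^p-C_\theta\lambda(\psi w)^p,\tag{8}$$
with $c_1>0$ independent of $\theta$ and $K$. Since $w$ vanishes outside $A$,
$$\lambda(\psi w)^p\le\Big(\int_A\omega^{N/p}\Big)^{p/N}\|\psi w\|_q^p\le K^{-p^2/N}\|\psi w\|_q^p.\tag{9}$$

Applying (H) in each ball gives
$$Q(\chi w)\ge S\sum_i\|\chi w\|_{L^q(B_i)}^p+\delta\|\chi w\|_p^p.$$
Finally, $Q(z)\ge c\|z\|_q^p$, $u=\chi w+\psi^pw+z$ and $\psi u\le\psi w+z$. Therefore
$$\delta\|\chi w\|_p^p+c_1\|\psi w\|_q^p+Q(z)\ge c_2\big(\lambda^p+\|\psi u\|_q^p\big),$$
with $c_2>0$ independent of $\theta$ and $K$. Take $\theta=c_2/4$, then take $K$ large, and combine these estimates with (7)–(9). ∎

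*Proof of Proposition 8.* Since $Q(u)=Q(u_+)+Q(u_-)\ge Q(u_+)$, we need only consider $u\ge0$. Steps 1 and 2 prove the following claim.

**Claim.** *There are $\sigma_0,c_0>0$ such that, whenever $0\le u\in\mathcal M$ and $(\nu_u,y)$ is balanced with $\kappa\le\sigma_0$,*
$$Q(u)\ge Sk^{p/N}+c_0\lambda(u)^p.\tag{10}$$

Suppose not. Then there are balanced pairs $(\nu_{u_n},y^n)$ with $\kappa\to0$, $y^n\to y$ and
$$Q(u_n)\le Sk^{p/N}+o(\lambda_n^p),\qquad\lambda_n=\lambda(u_n).\tag{11}$$
It follows that $\nu_{u_n}\to\frac1k\sum\delta_{y_i}$. Hence $u_n\rightharpoonup0$ in $X$ and $\lambda_n\to0$. Put $B_i=B(y_i,2r)$.

**Step 1.** We show that, along a subsequence,
$$\int_{B_i}u_n^{q-1}=o(\lambda_n^{p-1}).\tag{12}$$
For measurable $A\subset B_i$, Hölder's inequality gives
$$\int_Au_n^{q-1}\le\|u_n\|_{L^p(A)}^{p-1}\Big(\int_Au_n^{p(q-p)}\Big)^{1/p},\tag{13}$$
and $\|u_n\|_{L^p(B_i)}\le C\lambda_n$. If $N>p^2$, then $p(q-p)<q$. The last factor in (13) then tends to zero, which proves (12).

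Now let $N=p^2$. Then $p(q-p)=q$ and $U\notin L^p(\mathbb R^N)$. Choose $r_n\to0$ so slowly that $\lambda_n/r_n\to0$ and $\nu_{u_n}(B(y_i,r_n))\to1/k$. Cutting off $u_n$ between the radii $r_n$ and $2r_n$ about $y_i$ gives functions $v_{i,n}$ with
$$\|v_{i,n}\|_q^q\to1/k,\qquad\sum_i\|\nabla v_{i,n}\|_p^p\le Sk^{p/N}+o(1).$$
In normal coordinates at $y_i$, the Sobolev inequality bounds each term of the sum below by $Sk^{-p/q}-o(1)$. So each $v_{i,n}$ is a minimizing sequence for $S$.

By (F1), rescalings of $v_{i,n}$ with some parameters $(x_n,\rho_n)$ converge in $L^q$ to $k^{-1/q}U$. Since $U\notin L^p$, Fatou's lemma gives $\rho_n^{-p}\int v_{i,n}^p\to\infty$. Thus $\rho_n=o(\lambda_n)$.

Let $A_n$ be the ball of centre $x_n$ and radius $R\rho_n$ in these coordinates. Then
$$\|u_n\|_{L^p(A_n)}\le CR\rho_n=o(\lambda_n),\qquad\limsup_n\int_{B_i\setminus A_n}u_n^q\le\int_{|x|>R}U^q.$$
Apply (13) to $A_n$ and to $B_i\setminus A_n$. Letting $n\to\infty$ and then $R\to\infty$ gives (12).

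**Step 2.** Apply Lemma 9 with $\psi=0$ near each $y_i$ and $\psi=1$ outside $\bigcup B(y_i,r/2)$. Put
$$w_n=(u_n-T_n)_+,\qquad\Lambda_n=\lambda_n^p+\|\psi u_n\|_q^p\to0.$$
For large $n$, the quantity $\nu_0$ of the pair $(\nu_{u_n},y^n)$ is at most $\|\psi u_n\|_q^q=o(\Lambda_n)$. By (6), $\int_{B_i}u_n^q\ge1/k-o(\Lambda_n)$. Pointwise,
$$u_n^q-(\chi w_n)^q\le q\psi^pu_n^q+qT_nu_n^{q-1}.$$
The integral of $\psi^pu_n^q$ is at most $\|\psi u_n\|_q^p\|u_n\|_{L^q(\operatorname{supp}\psi)}^{q-p}=o(\Lambda_n)$. The integral of $T_nu_n^{q-1}$ over $B_i$ is $o(\lambda_n^p)$, by (12). Hence
$$\int_{B_i}(\chi w_n)^q\ge1/k-o(\Lambda_n).$$
Lemma 9 now gives $Q(u_n)\ge Sk^{p/N}+(c-o(1))\Lambda_n$. This contradicts (11) and proves the claim.

**Step 3.** Take $\sigma\le\sigma_0$ so small that $2\sigma/r<1/k$ and
$$k(1/k-2\theta)^{p/q}+c_*\theta^{p/q}>k^{p/N}\qquad\text{for }0<\theta\le\sigma/r.\tag{14}$$
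Here $c_*\in(0,1]$ is the constant in (F1), with $c_*=1$ if there is no boundary. This choice is possible because $p/q<1$.

Suppose $\inf_{L_\sigma}E\le k$. By (10), a nonnegative minimizing sequence satisfies $\lambda(u_n)\to0$. Thus $u_n\rightharpoonup0$ and $\|\nabla u_n\|_p^p\to Sk^{p/N}$. By (F1), a subsequence of $\nu_{u_n}$ converges to a purely atomic measure $\nu=\sum\alpha_j\delta_{x_j}$. For some $y\in Y$, the pair $(\nu,y)$ is balanced and has $\kappa=\sigma$. Moreover,
$$k^{p/N}\ge\sum_i\sum_{x_j\in B(y_i,r)}\alpha_j^{p/q}+c_*\nu_0^{p/q}\ge\sum_i\nu_i^{p/q}+c_*\nu_0^{p/q}.$$

By (6) and (14), $\nu_0=0$ and $\nu_i=1/k$, so equality holds throughout. Strict subadditivity of $\alpha\mapsto\alpha^{p/q}$ forces each ball $B(y_i,r)$ to contain exactly one atom. Since $b_i=0$, that atom is at $y_i$. Then $\kappa=0$, a contradiction. ∎

## 5. The test family links with the barrier

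A *deformation* is a continuous map $(\tau,u)\mapsto\Phi_\tau(u)$ from $[0,1]\times\mathcal M$ to $\mathcal M$ with $\Phi_0=\mathrm{id}$ and $E(\Phi_\tau(u))\le E(u)$.

**Proposition 10.** *For all sufficiently small $\sigma>0$ and every deformation $\Phi$, the image of $\Phi_1\circ\gamma$ meets $L_\sigma$.*

We use the mod 2 degree. Consider a continuous section, with compact zero set, of a rank $n$ vector bundle over an $n$-manifold without boundary. Its degree is the parity of the number of zeros of a transverse approximation. The degree is unchanged by restriction to a neighbourhood of the zero set, and by homotopies whose total zero set is compact. It vanishes if there are no zeros.

*Proof.* Let $P$ denote subtraction of the mean from a $k$-tuple, and let $\bar t=(1/k,\dots,1/k)$. Unless stated otherwise, $m=(m_i)$, $b=(b_i)$ and $\kappa$ are evaluated at $(\nu_{\gamma(x,t,\varepsilon)},y)$.

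**Step 1: choice of constants.** Let
$$O=\Big\{(x,t,y)\in\Sigma^k\times\Delta\times Y:\ |x_i-y_i|<\tfrac r2,\ \big|t_i-\tfrac1k\big|<\tfrac1{2k}\text{ for all }i\Big\}.$$
By (B4), the functions $m,b,\kappa$ extend continuously to $\overline O\times[0,\varepsilon_1]$. At $\varepsilon=0$ their values are
$$m_i=t_i,\qquad b_i=t_i(x_i-y_i),\qquad\kappa=\sum t_i|x_i-y_i|.$$
For $\tau\in[0,1]$ put
$$Z_\tau=\big((1-\tau)Pm+\tau Pt,\ (1-\tau)b+\tau(x-y)\big).$$
At $\varepsilon=0$ this vanishes only when $t=\bar t$ and $x=y$. By compactness, along zeros of $Z_\tau$ and uniformly in $\tau$,
$$t\to\bar t,\qquad x-y\to0,\qquad\kappa\to0\qquad\text{as }\varepsilon\to0.\tag{15}$$

First choose $\varepsilon_2\in(0,\varepsilon_1)$ such that no $Z_\tau$ vanishes on $\partial O\times[0,\varepsilon_2]$. Next take $\sigma$ so small that the following three conditions hold.

- (a) $\inf_{L_\sigma}E>k$.
- (b) $\kappa>\sigma$ on $\overline O\times\{\varepsilon_2\}$.
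- (c) If $(\nu_{\gamma(x,t,\varepsilon)},y)$ is balanced and $\kappa\le\sigma$, then $\varepsilon<\varepsilon_2$, and $(x,t,y)\in O$ after a permutation of the pairs $(x_i,t_i)$.

Condition (a) is Proposition 8. Condition (b) follows from compactness, since $\kappa>0$ for absolutely continuous measures.

For (c), take a convergent sequence of balanced parameters with $\kappa\to0$. Then $\nu_\gamma\to\frac1k\sum\delta_{y_i}$. This limit is singular, so $\varepsilon\to0$. By (B4), the limit of $x$ is a permutation of $y$, and $t\to\bar t$. So (c) holds for small $\sigma$.

Finally choose $\varepsilon_0\in(0,\varepsilon_2/2)$ so small that two more conditions hold.

- (d) $k(1+C_0\varepsilon_0^a)<\inf_{L_\sigma}E$.
- (e) $\kappa<\sigma$ at all zeros of all $Z_\tau$ in $\overline O\times\{\varepsilon_0\}$.

This is possible by (a) and (15).

**Step 2: a family of sections.** On the compact set $\Sigma^k\times\Delta\times[\varepsilon_0,\varepsilon_1]\times Y$, define
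$$\Psi_\tau=\big(P(F(x_i))_i,\ Pm,\ b,\ \kappa-\sigma\big)\in W^{N-1}\oplus W\oplus(\mathbb R^N)^k\oplus\mathbb R.$$
In this formula $m,b,\kappa$ are evaluated at $(\nu_{\Phi_\tau(\gamma(x,t,\varepsilon))},y)$.

At a zero of $\Psi_\tau$, all $x_i$ lie in one fibre of $F$ and $\Phi_\tau(\gamma)\in L_\sigma$. Hence $E(\gamma)\ge\inf_{L_\sigma}E>k$. By Proposition 7 and (d), every zero lies in the open manifold
$$\mathcal P=\{x_i\text{ distinct and not in }\partial\Sigma,\quad t_i>0,\quad\varepsilon_0<\varepsilon<\varepsilon_1,\quad y\in Y\}.$$
So the total zero set is a compact subset of $[0,1]\times\mathcal P$. The dimension of $\mathcal P$ is
$$kN+(k-1)+1+(N-1)(k-1),$$
which equals the dimension of the target.

The group $\Gamma=S_k\times G$ acts freely on $\mathcal P$: the factor $S_k$ permutes the pairs $(x_i,t_i)$, and $G$ permutes the $y_i$. On the target, let $S_k$ act on the first summand, and let $G$ act on the second and third. Each $\Psi_\tau$ is equivariant, so it defines a section of a vector bundle over $\mathcal P/\Gamma$. The degree of this section does not depend on $\tau$.

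**Step 3: the degree is one.** By (c), the zeros of $\Psi_0$ lie in the $\Gamma$-translates of $\mathcal O=O\times(\varepsilon_0,\varepsilon_2)$. Distinct translates are disjoint, and the stabilizer of $\mathcal O$ is the diagonal copy of $G$. So we may compute the degree on $\mathcal O/G$.

Consider the $G$-equivariant homotopy
$$H_\tau=\Big(P(F(x_i))_i,\ Z_\tau,\ (1-\tau)(\kappa-\sigma)+\tau(\varepsilon-\varepsilon_2/2)\Big),\qquad H_0=\Psi_0.$$
It has no zeros on $\partial\mathcal O$:

- On $\partial O\times[\varepsilon_0,\varepsilon_2]$ we have $Z_\tau\neq0$.
- At $\varepsilon=\varepsilon_2$ the last component is positive, by (b).
- At $\varepsilon=\varepsilon_0$ the last component is negative wherever $Z_\tau=0$, by (e).

The equation $H_1=0$ says
$$t=\bar t,\qquad x=y,\qquad\varepsilon=\varepsilon_2/2,\qquad(F(y_i))_i=0.$$
By (Y), it has exactly one solution in $\mathcal O/G$, and this solution is nondegenerate. The degree is therefore $1$. Hence $\Psi_1$ has a zero, and at that zero $\Phi_1(\gamma)\in L_\sigma$. ∎

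## 6. Proofs of the theorems

**Proof of Theorem 1.** Fix $\sigma$ as in Propositions 8 and 10. Choose $\underline c$ with
$$k<\underline c\le\min\Big\{\inf_{L_\sigma}E,\ k+\eta_k\Big\}.$$

Suppose there is no Palais–Smale sequence at any level in $[\underline c,k+\eta_k]$. Then $\|E'(u)\|$ is bounded away from zero when $\frac12\le\|u_+\|_q\le2$ and $E(u)$ lies in a slightly larger interval. Follow a pseudo-gradient flow of speed at most one for a fixed short time, and then normalize back to $\mathcal M$. This never increases $E$, and it lowers $E$ by a fixed amount on $\{\underline c\le E\le k+\eta_k\}$. Finitely many repetitions give a deformation with
$$\Phi_1(\{E\le k+\eta_k\})\subset\{E<\underline c\}.$$
By Proposition 7, $\Phi_1\circ\gamma$ then misses $L_\sigma$. This contradicts Proposition 10.

So there is a Palais–Smale sequence at some level in $(k,k+\eta_k]$. Since $\eta_k<1/2$, this level is not in $\frac12\mathbb Z$. Lemma 3 completes the proof. ∎

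**Proof of Theorems A, B and C.** In settings (C) and (N), coercivity applied to constants gives $\int h>0$. Thus $h$ is positive at some interior point. By Lemma 2, (H) holds under the assumptions of each theorem.

By Theorem 1, the residues of $E(u_k)$ modulo $\frac12$ lie in $(0,\eta_k]$. They are positive and tend to zero. So along a subsequence the energies $E(u_k)$ are pairwise distinct, and (1) has infinitely many solutions.

Now let $p=2$, let $M$ be compact and let $h$ be smooth. Suppose this subsequence were bounded in $L^\infty$. By elliptic estimates, a further subsequence converges in $C^{2,1/2}$ to a nonnegative solution $u$. It is nonzero because $\inf E>0$. By the maximum principle and Hopf's lemma, $\min_Mu>0$.

Near $u$, the functional $I(v)=\frac12Q(v)-\frac1q\int v^q$ and its Euler–Lagrange operator are real analytic on $C^{2,1/2}$, with the Neumann condition imposed in setting (N). The linearized operator is Fredholm of index zero. A Lyapunov–Schmidt reduction and the Łojasiewicz gradient inequality show, as in [Si], that $I$ is constant on the critical points near $u$. On solutions $I=S^{N/p}E/N$, so this contradicts the distinctness of the energies. Hence the solution set is unbounded in $L^\infty$.

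Finally, let $M$ be closed, with $N\ge4$ and $N\ne6$. Druet [D2] proved that a bounded-energy sequence of solutions can be unbounded in $L^\infty$ only if $h=c_N\mathrm{Scal}$ at some point; see also [RV, Theorem 1.1]. If $h>c_N\mathrm{Scal}$ everywhere, the energies are therefore unbounded. ∎
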